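# Quasihomogeneous Lorentzian metrics and collapsing null hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract**

It is shown that a smooth Lorentzian metric on a closed manifold of any dimension which is locally homogeneous on a dense open set is locally homogeneous everywhere. For these metrics the open dense orbit in Gromov's theorem is therefore the whole manifold. The proof shows that a homogeneous region with non-empty boundary is foliated by totally geodesic null hypersurfaces whose generators collapse, with bounded curvature, as the boundary is approached. The geometry transverse to the generators then yields a complete flow which contracts a finite volume, a contradiction.

## 1. Introduction

The open-dense orbit theorem of Gromov [9] is a basic tool in the study of rigid geometric structures. For structures such as pseudo-Riemannian metrics and affine connections, it says that a dense orbit of the local automorphisms is open. The question whether, on a compact manifold, such an orbit must be everything goes back to D'Ambra and Gromov [4]; see also [2, 8]. In this paper it is answered for Lorentzian metrics.

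All objects are $C^\infty$. The manifold $M$ is connected and of dimension $n\ge 2$, and closed means compact without boundary. Let $g$ be a Lorentzian metric on $M$ and $\Phi$ a finite, possibly empty, family of tensor fields. A local symmetry is a local isometry preserving $\Phi$. By a Killing field we mean a locally defined vector field whose flow consists of local symmetries. The pair $(g,\Phi)$ is locally homogeneous on an open set if the Killing fields span the tangent space at each point of that set. For a connected open set this is equivalent to transitivity of the local symmetries.

**Theorem 1** Let $(M,g)$ be a closed Lorentzian manifold. If the local isometries have a dense orbit, in particular if the isometry group has one, then $(M,g)$ is locally homogeneous.

By Gromov's theorem this follows from the next statement, in which different components of the open set need not have the same local model.

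**Theorem 2** Let $(M,g)$ be a closed Lorentzian manifold and $\Phi$ a finite family of tensor fields on $M$. If $(g,\Phi)$ is locally homogeneous on a dense open subset then it is locally homogeneous on $M$.

The Riemannian analogue holds because constancy of the scalar curvature invariants implies local homogeneity [12]. In Lorentzian signature these invariants do not even detect flatness. For affine connections the analogue is false, since Dumitrescu and Guillot [6] found analytic counterexamples on compact surfaces. There are positive results in the presence of hyperbolic dynamics, notably [1].

The earlier results for general Lorentzian metrics known to me concern dimension three. Dumitrescu [5] treated closed analytic three-manifolds. Frances [8] treated closed smooth three-manifolds whose global isometry group has a dense orbit. The local analytic problem in dimension three is the subject of [7]. Theorem 2 needs no restriction on the dimension, no analyticity and no global isometries. Compactness cannot be omitted, as is shown in section 4.

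The proof has a point of contact with an idea of Rendall [13]. He added a small multiple of the square of a timelike one-form to $g$, so that the generators of a totally geodesic null hypersurface become short. The curvature terms which could blow up turn out to vanish, and so the hypersurface can be studied as a collapsing Riemannian manifold. Here the implication goes the other way. At the boundary of a homogeneous region a canonical null vector collapses while the curvature stays bounded, and this forces its orthogonal hypersurfaces to be totally geodesic. The Riemannian geometry which survives the collapse is then used to reach a contradiction.

Some of the steps have antecedents. The link between non-closed orbits of curvature tensors and aligned null directions is due to Coley, Hervik and Pelavas [3, 10]. Zeghib [16] obtained totally geodesic null foliations from divergent sequences of isometries. The volume spanned by Killing fields is used in [6, 7] to exclude unimodular simply transitive algebras, and Lemma 5 adapts that device to non-compact isotropy.

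The collapse is analysed in section 2 and Theorem 2 is proved in section 3. Section 4 contains a sharper statement for analytic metrics and some examples.

## 2. Collapse of a null direction

Assume the hypotheses of Theorem 2. After passing to a double cover, there is a vector field $T$ on $M$ with $g(T,T)=-1$. Boundedness will always refer to the Riemannian metric
$$h=g+2\,T^\flat\otimes T^\flat .$$
A frame is a basis $e=(e_+,e_1,\dots,e_{n-2},e_-)$ of a tangent space with $g(e_+,e_-)=1$, $g(e_i,e_j)=\delta_{ij}$, all other products zero, and $g(e_+,T)>0$. The frames form a principal bundle $P$. Its group $H$ is the orthochronous Lorentz group, with Lie algebra $\mathfrak h$.

Let $\kappa(e)$ be the list of components in $e$ of the curvature $R$, of $\Phi$, and of all their covariant derivatives, with all indices lowered. Let $\kappa^j$ be the part involving at most $j$ derivatives. Put $m=\dim H+1$, and let $k$ be the largest dimension of an $H$-orbit in $\kappa^m(P)$. Over a point where the Killing fields span, the image of $d\kappa^m$ is the tangent space to the orbit. Such points are dense, so
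$$\operatorname{rank}d\kappa^m\le k\quad\text{on }P.\tag{1}$$
This is the only use made of the homogeneity hypothesis.

Let $\Omega$ be a component of the open subset of $M$ over which the orbit has dimension $k$. By (1) and the constant rank theorem, $\kappa^m$ maps the frames over $\Omega$ onto a single orbit $\mathcal O$.

It follows that $\Omega$ is locally homogeneous, by the following argument of Singer [15]. Fix a frame over $\Omega$ and let $\kappa_*$ be the value of $\kappa$ there. For $j\le m$ the sets $B_j=\{\kappa^j=\kappa^j_*\}$ are decreasing principal subbundles over $\Omega$. By the choice of $m$, some $B=B_{j+1}$ is open in $B_j$. The solder and connection forms identify the tangent spaces of $P$ with $\mathbb R^n\oplus\mathfrak h$, and in these terms $d\kappa^j$ is determined by $\kappa^{j+1}$. Thus they identify all tangent spaces of $B$ with one fixed subspace. Their structure equations on $B$ have constant coefficients, so $B$ is locally a Lie group. Consequently any two frames in $B$ are related by a local symmetry, $\kappa=\kappa_*$ on $B$, and $g$ and $\Phi$ are analytic in suitable charts of $\Omega$.

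The structure group $I$ of $B$ is the stabilizer of $\kappa_*$. We may replace $B$ by its translate under any element of $H$. A tensor field on $\Omega$ is called *invariant* if its components are constant on $B$. Equivalently, it is preserved by all local symmetries of $\Omega$ which preserve time orientation. Covariant derivatives and brackets of invariant fields are invariant, and invariant functions are constant.

If $\Omega=M$ there is nothing more to prove. **From now on suppose that $\Omega\ne M$.** Fix a smooth path $\sigma:[0,1]\to M$ with $\sigma([0,1))\subset\Omega$ and $\sigma(1)\in\partial\Omega$. Over $\partial\Omega$ the orbit of $\kappa^m$ has dimension less than $k$, so $\kappa^m$ takes values in $\overline{\mathcal O}\setminus\mathcal O$ there. In particular $\mathcal O$ is not closed.

The *weight* of a component is the number of its indices equal to $+$ minus the number equal to $-$. The boost $e_+\mapsto\lambda^{-1}e_+$, $e_-\mapsto\lambda e_-$ multiplies components of weight $w$ by $\lambda^{-w}$. Call this operation $a_\lambda$. For $t\in S=\mathbb R^{n-2}$, the null rotation
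$$e_+\mapsto e_+,\qquad e_i\mapsto e_i-t_ie_+,\qquad e_-\mapsto e_-+\sum t_ie_i-\tfrac12|t|^2e_+$$
acts on components by $\exp\nu_t$, where $\nu_t$ is linear in $t$ and lowers weights by one. We have $a_\lambda\nu_ta_\lambda^{-1}=\nu_{\lambda t}$.

By the Kostant–Rosenlicht theorem [14], the orbits of a connected group of unipotent matrices are closed. The Iwasawa decomposition of $H$ then shows that a point fixed by all $a_\lambda$ has a closed $H$-orbit. Hence
$$\text{no point of }\mathcal O\text{ is purely of weight zero.}\tag{2}$$

**Lemma 1** The bundle $B$ can be chosen so that $N=e_+$ is a well-defined invariant vector field on $\Omega$ and:

(i) all components of $\kappa_*$ of positive weight vanish;

(ii) the function $\lambda=g(N,T)$ tends to zero at $\partial\Omega$;

(iii) $\nabla_XN$ is proportional to $N$ whenever $X$ is orthogonal to $N$.

**Proof** Take frames over $\Omega$ converging to a frame over $\partial\Omega$. By the Cartan decomposition, their values of $\kappa$ are $c_ja_{\lambda_j}c_j'\kappa_*$, where $\lambda_j\le1$ and $c_j,c_j'$ lie in a compact group. The limit of $\kappa^m$ is not in $\mathcal O$, so $\lambda_j\to0$. We may assume $c_j'\to c'$. Each component of $a_{\lambda_j}c_j'\kappa_*$ is bounded, so $c'\kappa_*$ has no components of positive weight. Translating $B$ gives (i).

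Call a null line over $\Omega$ *aligned* if the positive weight components of $\kappa^m$ vanish in frames with $e_+$ on that line. There is only one such line at each point. Otherwise we could put $e_+$ and $e_-$ on two of them, contradicting (2). So $I$ preserves the line of $e_+$. An element of $I$ which rescaled $e_+$ non-trivially would be conjugate to a non-trivial boost times a rotation of the $e_i$. Such a product fixes only tensors of weight zero, again contradicting (2). Thus $I$ fixes $e_+$, and $N$ is well defined.

Given $e\in B$, apply the boost with parameter $\lambda=g(N,T)$ and then the null rotation with $t_i=g(e_i,T)$. The resulting frame $f$ satisfies $T=f_--\frac12f_+$, so it lies in a fixed compact subset of $P$. Moreover
$$\kappa(f)=\exp(\nu_t)\,a_\lambda\kappa_*=a_\lambda\exp(\nu_{t/\lambda})\,\kappa_*.\tag{3}$$
Thus $a_\lambda^{-1}\kappa^m(f)$ lies in the closed set $\exp(\nu_S)\kappa_*^m\subset\mathcal O$.

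Consider a sequence of these frames $f$ converging to a frame over $\partial\Omega$. If $\lambda$ had a finite positive limit along a subsequence, the limit of $\kappa^m(f)$ would lie in $\mathcal O$. If $\lambda\to\infty$ along a subsequence, then by (i) $a_\lambda^{-1}\kappa^m(f)$ would converge to a point of weight zero, contrary to (2). This proves (ii).

Finally, transport $e\in B$ parallelly along the geodesic with initial velocity $X\perp N$. At the initial point, every derivative of a component of $\kappa$ of positive weight is a combination of components of positive weight, and so vanishes. By analyticity the transported vector $e_+$ remains aligned. It is therefore proportional to $N$, which proves (iii). ∎

By (iii), $N^\perp$ is tangent to a foliation by totally geodesic null hypersurfaces. On each of them $h$ is a metric of the kind used in [13], and $h(N,N)=2\lambda^2$ tends to zero at $\partial\Omega$. By (ii), $\lambda$ is bounded and the sets $\{\lambda\ge\epsilon\}$, $\epsilon>0$, are compact subsets of $\Omega$.

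The group $I$ is an algebraic subgroup of the stabilizer $O(S)\ltimes S$ of $e_+$. Hence $U=I\cap S$ is a linear subspace and $I/U$ is compact. This compact group has a fixed point in the affine space $S/U$. After translating $B$ by a null rotation, which changes nothing in Lemma 1, we therefore have
$$I=K\ltimes U,\qquad K\subset O(S).$$

We work with local sections of $B$ and identify $S$ with the span of the $e_i$. By (iii) there are a local one-form $\omega$ and a vector $\tau\in S$ such that
$$\nabla_XN=\omega(X)N+g(N,X)\tau\quad\text{for all }X.\tag{4}$$
Modulo $N$ the vector $\tau$ does not depend on the section, so its components are constant. The one-form $\mu=\omega+\tau^\flat$ is invariant, because $\mathcal L_Ng=\mu\otimes N^\flat+N^\flat\otimes\mu$.

Put $\tau'=\tau-\lambda^{-1}g(\tau,T)N$. This vector is orthogonal to $T$, so $h(\tau',\tau')=g(\tau,\tau)$ is constant. From (4),
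$$d\log\lambda=\mu-\tau'^\flat+\lambda^{-1}g(N,\nabla T)=\mu+O(1).\tag{5}$$
Since $\lambda\to0$ along $\sigma$, the form $\mu$ is unbounded.

Write $\kappa_*=\kappa_0+\kappa_{-1}+\cdots$ according to weight. Then $\kappa_0=\lim_{\lambda\to0}a_\lambda\kappa_*$ is the part which survives the collapse. Define
$$S_0=\{t\in S:\nu_t\kappa_0=0\},$$
and let $S_1$ be its orthogonal complement in $S$. The components of a vector $V$ in these spaces are written $V_0$ and $V_1$.

The space $S_0$ contains $U$ and is preserved by $K$. The invariant vector fields orthogonal to $N$ are the fields $bN+v$, where $b$ is constant and $v\in S$ is orthogonal to $U$ and fixed by $K$. It follows that if $V$ is such a field, then so is $V_0$.

**Lemma 2** An invariant one-form which vanishes on $N$ and on $S_0$ is bounded.

**Proof** By (3), the part of $\kappa(f)$ of weight $-1$ is $\nu_t\kappa_0+\lambda\kappa_{-1}$. Each of its components is bounded, and so is $\lambda$. Finitely many components suffice to define $S_0$, so the projection of $t$ to $S_1$ is bounded. The vector dual to the given form is $bN+\sum v_ie_i$, with $b$ and $v\in S_1$ constant. It equals $(b\lambda+v\cdot t)f_++\sum v_if_i$, which is bounded. ∎

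**Lemma 3** Suppose $S_0\ne0$. There are a constant $c$ and a vector $\eta\in S_1$ such that:

(i) $g(R(X,e_-)N,Y)=c\,g(X,Y)$ and $g(R(X,Y)N,e_-)=0$ for $X,Y\in S_0$;

(ii) $g(\nabla_XY,Y')=g(X,Y)\,g(\eta,Y')$ for $X\in S$, $Y'\in S_1$ and any section $Y$ of $S_0$.

**Proof** Let $W$ be the span of $e_+$, $e_-$ and $S_0$, and let $\mathfrak h_0\subset\mathfrak h$ be the stabilizer of $\kappa_0$. Since $\mathfrak h_0$ contains the boosts, it is graded by weight.

For $t\neq0$, the element $\nu_t$, the corresponding null rotation $\bar\nu_t$ about $e_-$, and the boost span a copy of $\mathfrak{sl}_2$. In a finite-dimensional representation, a vector of weight zero killed by one of $\nu_t,\bar\nu_t$ is killed by both. The rotations in $\mathfrak h_0$ preserve $S_0$. Hence
$$\mathfrak{so}(W)\subset\mathfrak h_0\subset\mathfrak{so}(W)\oplus\mathfrak{so}(S_1).$$
The weight zero part of $R$, restricted to $W$, is thus an $\mathfrak{so}(W)$-invariant curvature tensor. It therefore has constant curvature, which gives (i).

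For $X\in\mathbb R^n$, let $\kappa_0'(X)$ be the list obtained by inserting $X$ into the outermost derivative slot of each differentiated entry of $\kappa_0$. The map $X\mapsto\kappa_0'(X)$ is $\mathfrak{so}(W)$-equivariant.

Let $\Gamma$ be the connection matrix of the section of $B$. Since $\kappa$ is constant on $B$, covariant differentiation in the direction $X$ turns the list $\kappa_*$ into $\Gamma(X)\kappa_*$. For $X\in S$ the matrix $\Gamma(X)$ preserves the line of $e_+$, by Lemma 1. Taking parts of weight zero gives
$$\kappa_0'(X)=\Gamma_0(X)\kappa_0\qquad(X\in S),$$
where $\Gamma_0(X)$ is the component of $\Gamma(X)$ in $\mathfrak{so}(S)$.

The vectors $X$ with $\kappa_0'(X)\in\mathfrak h\kappa_0$ thus form an $\mathfrak{so}(W)$-submodule containing $S$. Since $\dim W\ge3$, the module $W$ is absolutely irreducible, and this submodule is all of $\mathbb R^n$. We obtain an equivariant map
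$$\mathbb R^n\to\mathfrak h/\mathfrak h_0\to\mathfrak h/(\mathfrak{so}(W)\oplus\mathfrak{so}(S_1))\cong W\otimes S_1 .$$
By Schur's lemma it vanishes on $S_1$ and has the form $X\mapsto X\otimes\eta$ on $W$. For $X\in S$ its value is the block of $\Gamma_0(X)$ which maps $S_0$ to $S_1$. This is (ii). ∎

## 3. Divergence of invariant vector fields

The contradiction will come from computing a divergence in two ways. The first uses the finite volume of $\Omega$.

**Lemma 4** Every invariant vector field orthogonal to $N$ is complete on $\Omega$ and has zero divergence. In particular $\mu(N)=0$.

**Proof** The divergence of an invariant field is constant. If the field is complete then this constant is zero, since its flow maps $\Omega$ onto itself and $\Omega$ has finite volume.

The field $N$ is bounded and $\mu(N)$ is constant. By (5), $\log\lambda$ changes at a bounded rate along the integral curves of $N$. They therefore stay in a compact subset of $\Omega$ for bounded times. So $N$ has a complete flow $\varphi_s$, and by (4) $\mu(N)=\operatorname{div}N=0$.

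Other invariant fields may be unbounded, so we separate their motion along the generators from their transverse motion. Let $\mathcal I$ be the finite-dimensional space of invariant fields orthogonal to $N$. For $V\in\mathcal I$, equation (4) gives $[N,V]\in\mathcal I$ and $g([N,V],V)=0$. Thus $\operatorname{ad}N$ is skew on the Euclidean space $\mathcal I/\mathbb RN$, and
$$V^s=\varphi_s^*V=\exp(s\operatorname{ad}N)V$$
stays bounded in that quotient. Its derivative $[N,V^s]$ depends only on its class in the quotient. Hence $V^s=O(1+|s|)$ in $\mathcal I$.

The curve $\varphi_{s(r)}(\gamma(r))$ is an integral curve of $V$ provided that
$$\dot s=\lambda^{-1}g(V^s,T),\qquad\dot\gamma=V^s-\dot sN,$$
with the right hand sides evaluated at $\gamma$. Here $\dot\gamma$ is orthogonal to $T$, so $h(\dot\gamma,\dot\gamma)=g(V,V)$. Also $\mu(\dot\gamma)=\mu(V^s)$ is bounded, because $\mu(N)=0$. By (5), $\gamma$ stays in a compact subset of $\Omega$ for bounded $r$. On that subset $|\dot s|\le C(1+|s|)$. The solutions therefore exist for all $r$, and $V$ is complete. ∎

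Write $\mu_0$ for the component of $\mu^\sharp$ in $S_0$. Since $\mu(N)=0$, it is an invariant vector field. Since $\mu$ is unbounded, Lemma 2 gives
$$\mu_0\ne0.\tag{6}$$

**Lemma 5** $U\ne0$ and $\tau_0\ne0$.

**Proof** Put $l=\dim U$ and $q=\dim B$. The germs of Killing fields at each point of $\Omega$ form a space of dimension $q$, so they can be continued along paths in $\Omega$. In any frame of $B$, their jets $(\xi,\nabla\xi)$ fill the same subspace $\mathfrak d\subset\mathbb R^n\oplus\mathfrak h$. This subspace projects onto $\mathbb R^n$, with kernel the Lie algebra $\mathfrak i$ of $I$.

Fix a basis of $\mathfrak d$ whose first $n$ elements project to the standard basis of $\mathbb R^n$. Let its other elements $A_1,\dots,A_{q-n}$ consist of the null rotations $N\wedge E$, for $E$ in an orthonormal basis of $U$, and a basis of the Lie algebra of $K$.

For a local basis $\xi_1,\dots,\xi_q$ of Killing fields, let $J$ be the absolute value of the determinant of their jets in this basis. It does not depend on the frame in $B$, since $K$ is compact and $U$ is unipotent. A change of the $\xi_i$ multiplies $J$ by a constant. Hence
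$$\chi=d\log J+l\mu$$
is an invariant one-form on $\Omega$.

*The form $\chi$ is unbounded.* Continue the $\xi_i$ along $\sigma$. Their jets satisfy the linear equations [11]
$$\nabla_X\xi=AX,\qquad\nabla_XA=R(X,\xi),\tag{7}$$
whose coefficients are smooth on $M$. So they have limits at $\sigma(1)$. The exterior product of the $q$ jets has a component in $\Lambda^nTM\otimes\Lambda^{q-n}\mathfrak{so}(TM)$, namely
$$\Xi=\pm J\,(e_+\wedge e_1\wedge\dots\wedge e_-)\otimes(A_1\wedge\dots\wedge A_{q-n}).$$
Express this in the frame $f$ of (3). The first factor is unchanged. We have $N\wedge e_i=\lambda f_+\wedge f_i$, and the remaining $A_j$ keep their components in $\mathfrak{so}(S)$. Thus $|\Xi|_h\ge C^{-1}J\lambda^l$.

By (5), $d\log(J\lambda^l)=\chi+O(1)$. If $\chi$ were bounded, $\Xi$ would have a non-zero limit, and the limits of the $\xi_i$ would span $T_{\sigma(1)}M$. We could then write $\dot\sigma=\sum b_i\xi_i$ with bounded coefficients. Killing fields commute with $N$, so
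$$\nabla_{\dot\sigma}N=\sum b_i\nabla_N\xi_i=O(|N|_h).$$
By Gronwall's inequality $N$ could not tend to zero along $\sigma$, contradicting Lemma 1.

*The value of $\chi$ on $\mathcal I$.* Let $V\in\mathcal I$ and let $\gamma$ be an integral curve of $V$. Choose the Killing fields so that $\xi_{n+1},\dots,\xi_q$ vanish at one point of $\gamma$. Since they commute with $V$, they vanish along $\gamma$, and by (7) their covariant derivatives are parallel along $\gamma$.

Along $\gamma$ we then have $J=J_1J_2$. Here $J_1$ is the volume spanned by $\xi_1,\dots,\xi_n$, and $J_2$ is the absolute determinant of $\nabla\xi_{n+1},\dots,\nabla\xi_q$ with respect to the $A_j$. Because $[V,\xi_i]=0$, Lemma 4 gives
$$V\log J_1=\operatorname{div}V=0.$$
Parallel transport along $\gamma$ is an isometry on $N^\perp/N$ and carries $N$ to $\exp(-\int_\gamma\omega)N$. So it multiplies the volume element of the $l$ null rotations by $\exp(-l\int_\gamma\omega)$. It preserves that of the quotient of $\mathfrak i$ by them, which is a subalgebra of $\mathfrak{so}(N^\perp/N)$. Hence $V\log J_2=-l\,\omega(V)$, and
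$$\chi(V)=l\,g(\tau,V)\qquad(V\in\mathcal I).\tag{8}$$

In particular $\chi(N)=0$, so $\chi^\sharp\in\mathcal I$. Its component $V$ in $S_0$ also belongs to $\mathcal I$, and $V\ne0$ by Lemma 2. Now (8) gives
$$0<g(V,V)=\chi(V)=l\,g(\tau_0,V).$$
Thus $l\ne0$ and $\tau_0\ne0$. ∎

**Proof of Theorem 2** Differentiating (4) gives, for $X,Y\in S$,
$$R(X,Y)N=d\omega(X,Y)N,\qquad R(X,e_-)N\equiv\nabla_X\tau-g(\tau,X)\tau\pmod N .$$
By (6), Lemma 3 applies. Its first part shows that, for $X,Y\in S_0$,
$$d\omega(X,Y)=0,\qquad g(\nabla_X\tau,Y)=g(\tau_0,X)g(\tau_0,Y)+c\,g(X,Y).$$
In particular $\nabla\mu$ is symmetric on $S_0$.

By Lemma 3(ii), the $S_1$ components of $\tau$ and $\mu^\sharp$ contribute only multiples of $g(X,Y)$ to these covariant derivatives. A component along $N$ contributes nothing. Hence $g(\nabla_X\mu_0,Y)$ is symmetric on $S_0$, and the last equation holds for $\tau_0$ in place of $\tau$, with a different constant. To find that constant, put $Y=\tau_0$ and use the fact that $p=g(\tau_0,\tau_0)$ is constant. Since $p>0$ by Lemma 5, the result is
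$$g(\nabla_X\tau_0,Y)=g(\tau_0,X)g(\tau_0,Y)-p\,g(X,Y)\qquad(X,Y\in S_0).\tag{9}$$

Write $\mu_0=b\tau_0+v$, with $b$ constant and $v$ orthogonal to $\tau_0$. The field $v$ has constant length, and $g(\nabla_Xv,Y)$ is symmetric on $S_0$. Therefore
$$0=g(\nabla_{\tau_0}v,v)=g(\nabla_vv,\tau_0)=-g(v,\nabla_v\tau_0)=p\,g(v,v).$$
So $v=0$, and $b\ne0$ by (6). Thus $V=\tau_0=b^{-1}\mu_0$ is an invariant vector field orthogonal to $N$. Its divergence is
$$\operatorname{div}V=\sum_ig(\nabla_{e_i}V,e_i)+g(\nabla_{e_-}V,N)+g(\nabla_NV,e_-).$$

By (9) the trace over $S_0$ is $(1-\dim S_0)p$, and by Lemma 3(ii) the trace over $S_1$ is zero. By (4) the second term is $-g(V,\tau)=-p$.

For the third term we use $U\ne0$. The invariant endomorphism $\nabla V$ commutes with a non-zero null rotation in $\mathfrak i$. It therefore commutes with the square of that null rotation, which is a non-zero multiple of $X\mapsto g(N,X)N$. Applying both compositions to $e_-$ gives $\nabla_NV=g(\nabla_{e_-}V,N)N$. So the third term is also $-p$. Altogether
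$$\operatorname{div}V=-(1+\dim S_0)\,p<0,$$
which contradicts Lemma 4. Hence $\Omega=M$. ∎

## 4. Analytic metrics and examples

For analytic structures the open set need not be dense. The next result extends the theorem of [5] to all dimensions.

**Theorem 3** Let $g$ and $\Phi$ be real analytic on a closed manifold $M$, with $g$ Lorentzian. If $(g,\Phi)$ is locally homogeneous on some non-empty open set then it is locally homogeneous on $M$.

**Proof** The minors of $d\kappa^m$ of order $k+1$ vanish over the given open set. They are analytic, so they vanish on $P$. Thus (1) holds, and the arguments of sections 2 and 3 apply. ∎

The following examples show the role of the hypotheses.

**Example 1** Compactness cannot be dropped, even for analytic metrics. Let $g_0$ be the anti-de Sitter metric induced by $-2\,dx\,dx'-2\,dr\,dw+|dy|^2$ on the quadric $2xx'+2rw-|y|^2=1$, where $y\in\mathbb R^{n-3}$. The one-form $\alpha=r\,dx-x\,dr$ is null, so $g=g_0+r^2\alpha^2$ is an analytic Lorentzian metric. Where $r\ne0$, put $(u,v,z)=(x,x',y)/r$. Then $g$ takes the familiar Siklos form
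$$g=r^{-2}dr^2+r^2(-2\,du\,dv+|dz|^2)+r^6du^2 .$$
This is homogeneous under the translations of $u,v,z$ and the maps $(r,u,v,z)\mapsto(br,b^{-3}u,bv,b^{-1}z)$. On the other hand
$${\rm Ric}+(n-1)g=-(2n+6)\,r^2\alpha^2$$
vanishes exactly where $r=0$, so $g$ is not locally homogeneous. The computation is also valid for $n=3$, where it appears to conflict with the local non-existence statement of [7]. No result of that paper is used here.

**Example 2** The orbit $\mathcal O$ can fail to be closed under the hypotheses of Theorem 1, so that theorem is not a statement about curvature tensors alone. On a compact quotient of $PSL(2,\mathbb R)$, let $g_0$ be the metric given by the Killing form and $N$ the generator of the horocycle flow. This flow has dense orbits and preserves the non-Einstein metric $g=g_0+N^\flat\otimes N^\flat$. The geodesic flow carries $g$ to $g_0+\epsilon N^\flat\otimes N^\flat$ for every $\epsilon>0$. Hence the curvature data of $g_0$ lie in $\overline{\mathcal O}\setminus\mathcal O$.

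**Example 3** Density cannot be dropped in Theorem 2, nor replaced by constancy of the scalar invariants. Take $g=2\,du\,dv+a(u)^2dx^2$ on the three-torus, where $a>0$ is periodic and is constant on an interval without being constant. All scalar curvature invariants vanish and $g$ is flat on an open set, but $g$ is not locally homogeneous.

The Lorentzian signature enters the proof in two ways. The group $H$ has real rank one, so that a degeneration singles out one null line. In addition the metric on $N^\perp/N$ is positive definite, which is what controls the transverse motion in Lemma 4. Both properties fail in signature $(p,q)$ with $p,q\ge2$, and the present argument does not decide whether Theorem 1 holds there.

## References

[1] Benoist, Y., Foulon, P., Labourie, F.: Flots d'Anosov à distributions stable et instable différentiables. J. Amer. Math. Soc. 5, 33-74 (1992).

[2] Benveniste, E. J., Fisher, D.: Nonexistence of invariant rigid structures and invariant almost rigid structures. Comm. Anal. Geom. 13, 89-111 (2005).

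[3] Coley, A., Hervik, S., Pelavas, N.: Spacetimes characterized by their scalar curvature invariants. Class. Quantum Grav. 26, 025013 (2009).

[4] D'Ambra, G., Gromov, M.: Lectures on transformation groups: geometry and dynamics. Surveys in Differential Geometry 1, 19-111 (1991).

[5] Dumitrescu, S.: Dynamique du pseudo-groupe des isométries locales sur une variété lorentzienne analytique de dimension 3. Ergodic Theory Dynam. Systems 28, 1091-1116 (2008).

[6] Dumitrescu, S., Guillot, A.: Quasihomogeneous analytic affine connections on surfaces. J. Topol. Anal. 5, 491-532 (2013).

[7] Dumitrescu, S., Melnick, K.: Quasihomogeneous three-dimensional real-analytic Lorentz metrics do not exist. Geom. Dedicata 179, 229-253 (2015).

[8] Frances, C.: Variations on Gromov's open-dense orbit theorem. Bull. Soc. Math. France 146, 713-744 (2018).

[9] Gromov, M.: Rigid transformations groups. In D. Bernard, Y. Choquet-Bruhat (eds.) Géométrie différentielle. Hermann, Paris, 1988.

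[10] Hervik, S.: A spacetime not characterized by its invariants is of aligned type II. Class. Quantum Grav. 28, 215009 (2011).

[11] Kostant, B.: Holonomy and the Lie algebra of infinitesimal motions of a Riemannian manifold. Trans. Amer. Math. Soc. 80, 528-542 (1955).

[12] Prüfer, F., Tricerri, F., Vanhecke, L.: Curvature invariants, differential operators and local homogeneity. Trans. Amer. Math. Soc. 348, 4643-4652 (1996).

[13] Rendall, A. D.: Compact null hypersurfaces and collapsing Riemannian manifolds. Math. Nachr. 193, 111-118 (1998).

[14] Rosenlicht, M.: On quotient varieties and the affine embedding of certain homogeneous spaces. Trans. Amer. Math. Soc. 101, 211-223 (1961).

[15] Singer, I. M.: Infinitesimally homogeneous spaces. Comm. Pure Appl. Math. 13, 685-697 (1960).

[16] Zeghib, A.: Isometry groups and geodesic foliations of Lorentz manifolds. Part I: Foundations of Lorentz dynamics. Geom. Funct. Anal. 9, 775-822 (1999).
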